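\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{q}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{thm}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\sE}{\mathcal E}
\newcommand{\sO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Exc}{Exc}

\title{Connections on log canonical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study algebraic connections, not assumed to be flat, on the smooth locus of a normal complex variety. On a log canonical variety, every such connection extends with logarithmic poles to a log resolution, together with any finite collection of endomorphism-valued forms. This is a special case of a theorem on arbitrary pairs: the Poincar\'e rank of a connection along an exceptional divisor is bounded, independently of the bundle and its rank, by the failure of pluricanonical forms to extend.

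The bound is sharp. Unlike the extension theorem for differential forms, the extension theorem for connections fails for rational singularities. The proof combines a theory of leading terms for non-integrable connections with the minimal model program and the generic semipositivity of orbifold cotangent sheaves.
\end{abstract}

\maketitle
\tableofcontents

\part{INTRODUCTION}

\section{Introduction}

A $1$-form is the same thing as a connection on the trivial line bundle. Each theorem about $1$-forms on singular spaces thus raises a question about connections on bundles of higher rank. Greb, Kebekus, Kov\'acs and Peternell proved in \cite{GKKP} that forms on the smooth locus of a log canonical variety acquire at worst logarithmic poles on a resolution. Here we answer the corresponding question for connections.

\subsubsection*{A simple case}

Let $X$ be a normal complex variety with one singular point. Let $\pi:\wt X\to X$ be a log resolution that is an isomorphism over $X_{\rm reg}$, with exceptional divisor $E$. Consider an algebraic vector bundle $\sE$ on $X_{\rm reg}=\wt X\setminus E$ with a connection $\nabla$.

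\begin{q}\label{q:main}
Can $\sE$ be extended over $E$ in such a way that $\nabla$ has only logarithmic poles?
\end{q}

Two cases are well understood. If $\nabla$ is flat, the answer is yes for every $X$, by Deligne's theory of regular singularities, \cite[Ch.~II]{Del}. If $\sE$ is trivial, then $\nabla$ is a matrix of $1$-forms, and the answer is yes when $X$ is log canonical, \cite{GKKP}, or has rational singularities, \cite{KS}.

A general connection has neither a monodromy representation nor a global matrix. The order of its pole depends on the extension of $\sE$, and the right extension has to be found.

\subsubsection*{Main result of this paper}

We show that Question~\ref{q:main} has a positive answer for all log canonical pairs, and we bound the smallest possible pole order for all other pairs. The proof applies to several connections and to endomorphism-valued forms at once, so we use the following notion.

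\begin{defn}[Differential systems]\label{def:system}
Let $(X,D)$ be a pair and set $X^\circ:=X_{\rm reg}\setminus\supp\lfloor D\rfloor$. A \emph{differential system} on $(X,D)$ is an algebraic vector bundle $\sE\neq0$ on $X^\circ$ with a finite list of operators. Each operator is either
\begin{enumerate}
\item a connection $\sE\to\sE\otimes\Omega^1$, or
\item a \emph{field} of some degree $k\geq1$, that is, a linear map $\sE\to\sE\otimes(\Omega^1)^{\otimes k}$.
\end{enumerate}
No integrability or compatibility is required. The system is \emph{logarithmic} along a prime divisor $E$ over $X$ if $\sE$ has a rational frame in which the matrices of all operators have at worst logarithmic poles at the generic point of $E$.
\end{defn}

In Section~\ref{ssec:rank} we attach to a system and a divisor $E$ its \emph{Poincar\'e rank} $\rho_E\geq0$. It is the least order of the pole, beyond a logarithmic one, that can be achieved by changing the frame and rescaling it by fractional powers of an equation of $E$. It vanishes exactly when the system is logarithmic along $E$.

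\subsection{Main results}

We start with the log canonical case.

\begin{thm}[Extension theorem for connections on lc pairs]\label{thm:ext}
Let $(X,D)$ be a log canonical pair, and let $\sE$ be a differential system on $(X,D)$ that is logarithmic along the components of $\lfloor D\rfloor$. Let $\pi:\wt X\to X$ be a log resolution and set $\wt D:=\Exc(\pi)+\pi_*^{-1}\lfloor D\rfloor$. Then $\sE|_{\wt X\setminus\wt D}$ extends to a reflexive sheaf on $\wt X$ on which all operators have at worst logarithmic poles along $\wt D$. For a suitable $\pi$, the extension can be chosen locally free.
\end{thm}

An arbitrary pair $(X,D)$ has a log canonical model $\mu:(X',D')\to X$, see Fact~\ref{fact:OX}. Define an effective exceptional $\bQ$-divisor $B$ on $X'$ by
$$
K_{X'}+D'=\mu^*(K_X+D)-B.
$$
For $m$ sufficiently divisible, $\mu_*\sO_{X'}(-mB)$ is the ideal of those functions whose product with a generator of $\sO_X(m(K_X+D))$ has only logarithmic poles on a resolution. In particular, $B=0$ if $(X,D)$ is log canonical.

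\begin{thm}[Bound for the Poincar\'e rank on arbitrary pairs]\label{thm:main}
Let $\sE$ be a differential system on a pair $(X,D)$. Let $P$ be an effective $\bQ$-Cartier $\bQ$-divisor on $X$ such that $\rho_{D_i}\leq\ord_{D_i}P$ for every component $D_i$ of $\lfloor D\rfloor$. Then
$$
\rho_E\leq\ord_EP+\ord_EB
$$
for every prime divisor $E$ over $X$.
\end{thm}

\begin{rem}
Take $D=P=0$. The bound $\rho_E\leq\ord_EB$ then involves nothing but pluricanonical forms on $X$. It holds for all connections on all bundles over $X_{\rm reg}$.
\end{rem}

\begin{rem}
A $p$-form is a field of degree $p$ on the trivial line bundle. For such systems, Theorem~\ref{thm:ext} is the theorem on extension with logarithmic poles, \cite[Thm.~16.1]{GKKP}. We do not use that result. We do not recover the second half of the main theorem of \cite{GKKP}, which removes the poles over the klt locus. For connections these poles cannot be removed, see Example~\ref{ex:quot}.
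\end{rem}

\subsection{Previous results}

For differential forms, the extension problem was studied by van Straten--Steenbrink and Flenner, \cite{SS,Fle}. It was solved for log canonical pairs in \cite{GKKP} and reduced to forms of top degree by Kebekus and Schnell, \cite{KS}. These works rest on Hodge theory. In positive characteristic, logarithmic extension fails even for strongly $F$-regular singularities, \cite[Thm.~D]{Kaw}.

For flat connections, the Poincar\'e rank is a classical invariant, cf.~\cite[Sect.~11]{Katz}. The behaviour of irregularity under specialisation and blowing up was analysed by Andr\'e and Kedlaya, \cite{And,Ked}. Flat bundles on the smooth locus of a klt variety are treated in \cite{GKP1}. Without flatness, Buchdahl and Harris showed that bundles with a holomorphic connection extend across subsets of codimension two in a manifold, \cite{BH}. On singular spaces flatness makes a real difference: curved connections can be irregular along exceptional divisors.

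\subsection{Applications}

Besides Theorem~\ref{thm:ext}, we deduce a pull-back theorem, Theorem~\ref{thm:pullback}. It shows that the Poincar\'e rank is semicontinuous on log canonical pairs, with no integrability assumption. In particular, a connection on the smooth locus of a log canonical variety induces an equation with regular singular points on every curve that meets the smooth locus.

\subsection{Outline of the paper}

Section~\ref{sec:notation} defines the Poincar\'e rank and lists the results that we quote. Section~\ref{sec:examples} discusses sharpness, and Part~\ref{part:app} derives the applications from Theorem~\ref{thm:main}.

Part~\ref{part:lead} contains the main new step. An irregular system has a non-zero leading term along a divisor. This term is a tensor, and its poles are controlled by the Poincar\'e ranks along the neighbouring divisors. A theorem of Campana and P\u{a}un turns this into a numerical inequality.

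Part~\ref{part:proof} applies the inequality along a minimal model program. The idea of treating the exceptional divisors one contraction at a time is taken from \cite{GKKP}.

\section{Notation, conventions and standard facts}\label{sec:notation}

\subsection{Pairs and their models}

We work over $\bC$ and use the terminology of \cite{KM}. A \emph{pair} $(X,D)$ consists of a normal quasi-projective variety and a $\bQ$-divisor with coefficients in $[0,1]$ such that $K_X+D$ is $\bQ$-Cartier. Resolutions are projective. For a $\bQ$-Cartier divisor on a model of $X$, the symbol $\ord_E$ denotes the coefficient of $E$ in its pull-back.

\begin{fact}[Log canonical models, \cite{OX}]\label{fact:OX}
For every pair $(X,D)$ there is a projective birational morphism $\mu:X'\to X$ with the following property. If $D'$ is the sum of $\mu_*^{-1}D$ and all $\mu$-exceptional prime divisors, then $(X',D')$ is log canonical and $K_{X'}+D'$ is $\mu$-ample.
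\end{fact}

The divisor $-B$ is therefore $\mu$-ample, and $B$ is effective by \cite[Lem.~3.39]{KM}. If $(X,D)$ is log canonical, then $\mu$ is the identity.

\begin{fact}[{Dlt models, \cite[Thm.~3.4]{Bir}}]\label{fact:MMP}
Let $Y_0\to X'$ be a log resolution of a log canonical pair $(X',D')$. Let $\Delta_0$ be the sum of the strict transform of $D'$ and the reduced exceptional divisor. Then there is a finite $(K_{Y_0}+\Delta_0)$-minimal model program over $X'$,
$$
(Y_0,\Delta_0)\dashrightarrow(Y_1,\Delta_1)\dashrightarrow\cdots\dashrightarrow(Y_\ell,\Delta_\ell),
$$
such that $K_{Y_\ell}+\Delta_\ell$ is the pull-back of $K_{X'}+D'$. Every step is a flip or a divisorial contraction, and all $(Y_i,\Delta_i)$ are $\bQ$-factorial and dlt.
\end{fact}

\begin{fact}[{Dlt pairs in codimension two, \cite[Sect.~9]{GKKP}}]\label{fact:cover}
Let $(Y,\Delta)$ be dlt, and let $Z\subset\supp\lfloor\Delta\rfloor$ be irreducible of codimension two in $Y$. Then the generic point of $Z$ has a Zariski neighbourhood with a finite cover $\gamma:V\to Y$, \'etale in codimension one, such that $(V,\gamma^*\lfloor\Delta\rfloor)$ is snc.
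\end{fact}

We also use adjunction, \cite[Ch.~4]{Kol}. Every component $S$ of $\lfloor\Delta\rfloor$ is normal, and the different $\Delta_S$ defines a log canonical pair with $K_S+\Delta_S=(K_Y+\Delta)|_S$. This formula is compatible with covers that are \'etale in codimension one.

The next lemma is a standard form of the negativity lemma, cf.~\cite[Lem.~3.6.2]{BCHM}.

\begin{lem}[Negativity on general fibres]\label{lem:neg}
Let $f:Y\to W$ be a projective birational morphism of normal quasi-projective varieties, with $Y$ $\bQ$-factorial. Let $H$ be ample on $Y$, and let $R$ be a $\bQ$-divisor on $Y$ whose positive part $R^+$ is non-zero and $f$-exceptional. Then there are a component $S$ of $R^+$ and a component $F$ of a general fibre of $S\to f(S)$ such that $R|_F\cdot H^{\dim F-1}<0$.
\end{lem}

\begin{proof}
Set $e:=\dim f(\supp R^+)$. Intersect $Y$ with the preimages of $e$ general hyperplane sections of $W$ and with $\dim Y-e-2$ general members of a very ample multiple of $H$. This gives a normal surface on which $f$ is generically finite. The restriction of $R^+$ to the surface is non-zero and contracted by $f$, so its self-intersection is negative. That number is a positive linear combination of numbers $R^+|_F\cdot H^{\dim F-1}$ with $F$ as in the statement, and one of these is negative. The effective divisor $R^+-R$ does not contain the general fibre $F$, and the claim follows.
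\end{proof}

\subsection{The Poincar\'e rank}\label{ssec:rank}

Fix a differential system of rank $r$. Let $K:=\bC(X)$, and let $M$ be the generic fibre of $\sE$. Let $E$ be a prime divisor over $X$, with valuation $v$ and valuation ring $\sO_v$. A derivation $\theta$ of $K$ is \emph{logarithmic} if $v(\theta\varphi)\geq v(\varphi)$ for all $\varphi\in K$. These derivations form a free $\sO_v$-module, dual to the logarithmic $1$-forms. Choose a basis $\theta_1,\dots,\theta_n$.

\begin{notation}[Letters and words]\label{not:words}
The components of the operators are additive endomorphisms of $M$. We index them by \emph{letters} $a$, and give each letter a weight $|a|$ and a derivation $\theta_a$.
\begin{enumerate}
\item A connection $\nabla$ gives the letters $T_a=\nabla_{\theta_i}$, with $|a|=1$ and $\theta_a=\theta_i$.
\item A field $\Phi$ of degree $k$ gives the letters $T_a=\Phi(\theta_{i_1},\dots,\theta_{i_k})$, with $|a|=k$ and $\theta_a=0$.
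\end{enumerate}
For a word $w=a_1\cdots a_l$, set $|w|:=\sum|a_j|$, $T_w:=T_{a_1}\cdots T_{a_l}$ and $\theta_w:=\theta_{a_1}\cdots\theta_{a_l}$. The Leibniz rule reads
\begin{equation}\label{eq:leibniz}
T_w(\varphi m)=\sum_{u\subseteq w}\theta_{w\setminus u}(\varphi)\,T_u(m),
\end{equation}
where $u$ runs over the subwords given by all subsets of positions.

Given a basis $e_1,\dots,e_r$ of $M$, let $\theta_a$ act on coordinates and write $T_a=\theta_a+A_a$. The map $A_a$ is $K$-linear. We put $A_w:=A_{a_1}\cdots A_{a_l}$, and denote by $G_w$ the $K$-linear map with $G_we_j=T_we_j$ for all $j$.
\end{notation}

A \emph{norm} on $M$ is a function of the form $\nu\bigl(\sum\varphi_je_j\bigr)=\min_j\bigl(v(\varphi_j)+c_j\bigr)$, where $e$ is a basis and the $c_j$ are real numbers. We then call $e$ \emph{orthogonal} for $\nu$. Any two norms differ by a bounded function on $M\setminus\{0\}$.

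Conversely, let $\nu$ be an ultrametric function at bounded distance from a norm, with $\nu(\varphi m)=v(\varphi)+\nu(m)$. Then $\nu$ is a norm. Indeed, the sets $\{\nu\geq c\}$ are $\sO_v$-lattices that cut out a flag in $\{\nu\geq0\}/\{\nu\geq1\}$, and any lift of a basis adapted to the flag is orthogonal.

For an additive map $T:M\to M$, set $\nu(T):=\inf_{m\neq0}\bigl(\nu(Tm)-\nu(m)\bigr)$. If $T$ is $K$-linear, the infimum can be computed on an orthogonal basis, and $v(\tr T)\geq\nu(T)$. A logarithmic derivation acting on the coordinates of an orthogonal basis satisfies $\nu(\theta)\geq0$. In particular, $\nu(T_a)>-\infty$ for all letters.

\begin{defn}[Poincar\'e rank]
The \emph{Poincar\'e rank} $\rho_E$ is the infimum of all $\sigma\geq0$ for which there is a norm $\nu$ with $\nu(T_a)\geq-\sigma|a|$ for every letter $a$.
\end{defn}

The condition does not depend on the basis $\theta_1,\dots,\theta_n$. Clearly $\rho_E=0$ if $E$ is a divisor on $X$ that meets $X^\circ$.

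\begin{lem}[Elementary properties]\label{lem:elementary}
Fix any basis of $M$.
\begin{enumerate}
\item\label{il:growth} The number $\rho_E$ is the infimum of all $\sigma\geq0$ for which there is a constant $C$ such that, for every word $w$, all entries of $G_w$ have valuation at least $-\sigma|w|-C$.
\item\label{il:log} We have $\rho_E=0$ if and only if the system is logarithmic along $E$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\nu(T_a)\geq-\sigma|a|$ for all letters, then $\nu(T_w)\geq-\sigma|w|$ for all words. Since norms are at bounded distance, the estimate in \eqref{il:growth} follows.

Conversely, assume the estimate, and let $\nu_0$ be the norm with $c_j=0$ in the given basis. By \eqref{eq:leibniz} we have $\nu_0(T_w)\geq-\sigma|w|-C$. Hence
$$
\nu(m):=\inf_w\bigl(\nu_0(T_wm)+\sigma|w|\bigr)
$$
is at bounded distance from $\nu_0$, where the empty word is included. Equation~\eqref{eq:leibniz} gives $\nu(\varphi m)\geq v(\varphi)+\nu(m)$, and applying this to $\varphi^{-1}$ gives equality. So $\nu$ is a norm, and $\nu(T_a)\geq-\sigma|a|$. This proves \eqref{il:growth}.

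The system is logarithmic if and only if some lattice is stable under all $T_a$, and then $\rho_E=0$. If $\rho_E=0$, choose a norm with $\nu(T_a)>-1/r$ for all $a$. Its values lie in at most $r$ cosets of $\mathbb Z$, so it takes no value in some interval $(c-1/r,c)$. The lattice $\{\nu\geq c\}$ is then stable.
\end{proof}

\subsection{Orders of tensors along a boundary}\label{ssec:orders}

Let $F$ be a normal variety and $\Gamma$ a $\bQ$-divisor with coefficients in $[0,1]$. Let $Z\subset F$ be a prime divisor with coefficient $\delta$ in $\Gamma$. Choose \'etale coordinates $z_1,\dots,z_d$ at a general point of $Z$, with $Z=\{z_1=0\}$. For a non-zero rational tensor $\tau=\sum\tau_I\,dz_{i_1}\otimes\cdots\otimes dz_{i_k}$, set
$$
\ord_Z^\Gamma\tau:=\min_I\bigl(\ord_Z\tau_I+\delta\cdot\#\{j: i_j=1\}\bigr),
\qquad
\Div_\Gamma\tau:=\sum_Z\ord^\Gamma_Z\tau\cdot Z.
$$
This is the order of $\tau$ in the orbifold frame $z_1^{-\delta}dz_1,dz_2,\dots,dz_d$, and it is independent of the coordinates. It does not decrease when $\Gamma$ is enlarged.

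\begin{obs}[Finite covers]\label{obs:cover}
Suppose that a finite cover has ramification index $e$ along a divisor $Z'$ over $Z$. Give $Z'$ a coefficient $\delta'\in[0,1]$ with $1-\delta'=e(1-\delta)$. Then pulling back multiplies the order by $e$. Indeed, \'etale locally $z_1=y^e$, and $dz_1$ has order $e-1+\delta'=e\delta$.
\end{obs}

\begin{lem}[Zeros of tensors]\label{lem:CP}
Let $(F,\Gamma)$ be a projective log canonical pair of dimension $d\geq1$ with $K_F+\Gamma$ pseudo-effective. Let $H$ be ample, and let $\tau$ be a non-zero rational tensor of degree $k\geq0$. Then
$$
\Div_\Gamma\tau\cdot H^{d-1}\leq k\,(K_F+\Gamma)\cdot H^{d-1}.
$$
\end{lem}

\begin{proof}
Let $F'\to F$ be a log resolution, and let $\Gamma'$ be the strict transform of $\Gamma$ plus the reduced exceptional divisor. Then $K_{F'}+\Gamma'$ is pseudo-effective. Let $\kappa:F''\to F'$ be a Kawamata cover adapted to $\Gamma'$. The orbifold frames above generate the orbifold cotangent bundle $\mathcal W$ on $F''$, whose determinant is $\kappa^*(K_{F'}+\Gamma')$. We compute degrees and slopes with respect to the pull-back of $H^{d-1}$, which is a movable class.

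By the theorem of Campana and P\u{a}un, \cite[Thm.~1.3]{CP}, every quotient of $\mathcal W$ has non-negative degree. It follows that $\mu_{\max}(\mathcal W)\leq\deg\mathcal W$. Maximal slopes are additive in tensor products, \cite[Thm.~4.2]{GKP2}, so $\mu_{\max}(\mathcal W^{\otimes k})\leq k\deg\mathcal W$. The tensor $\tau$ defines an inclusion $\sO(\kappa^*\Div_{\Gamma'}\tau)\subseteq\mathcal W^{\otimes k}$. Divisors that are exceptional over $F$ have degree zero, and the inequality follows.
\end{proof}

\subsection{Traces of products of matrices}

\begin{fact}[{\cite[Thm.~3.4]{Pro}}]\label{fact:procesi}
Consider finitely many generic $r\times r$ matrices over $\bQ$. The ring generated by the traces of all their products is generated by the traces of products of length less than $2^r$. Every product of the matrices is a linear combination, with coefficients in this ring, of products of length less than $2^r$.
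\end{fact}

These identities can be taken homogeneous in each matrix, and they specialise to matrices over any field of characteristic zero.

\section{Examples}\label{sec:examples}

\subsection{Sharpness of the bound}

\begin{ex}\label{ex:cone}
Let $X$ be the affine cone over a smooth plane curve of degree $d\geq4$, and let $\wt X$ be the blow-up of the vertex, with exceptional curve $E$. Then $(\wt X,E)$ is the log canonical model, and $B=(d-3)E$.

As in \cite[Sect.~3]{GKKP}, contract a homogeneous generator $\omega$ of the canonical sheaf with the Euler field. In suitable local coordinates with $E=\{t=0\}$, the resulting $1$-form is $\alpha=t^{3-d}du$. The connection $d+\alpha$ on the trivial line bundle thus has $\rho_E=d-3=\ord_EB$. Products with a smooth variety give equality in Theorem~\ref{thm:main} in every dimension at least two.
\end{ex}

We do not know whether a single connection can attain a positive bound $\ord_EB$ when $D=0$ and the non-lc locus has codimension at least three.

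\subsection{Rational singularities}

By \cite{KS}, all forms on the smooth locus of a rational singularity extend to a resolution. The analogue for connections is false.

\begin{ex}\label{ex:rational}
Let $X=\{x^4+y^4+z^4=0\}$. Let the cyclic group $G$ of order $16$ act with weights $(1,1,5)$. The action is free away from the vertex. The space $H^1(\wt X,\sO_{\wt X})$ is dual to the span of $\omega,x\omega,y\omega,z\omega$, on which $G$ acts with weights $3,4,4,8$. There are no invariants, and $\wt X/G$ has quotient singularities. Hence $X/G$ is a rational surface singularity.

Push the connection $d+\alpha$ of Example~\ref{ex:cone} forward to the smooth locus of $X/G$. This gives a connection of rank $16$ whose pull-back has $d+\alpha$ as a quotient. Pull-backs and quotients of logarithmic connections are logarithmic. The connection is therefore not logarithmic along the image of $E$ in $\wt X/G$.
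\end{ex}

\subsection{The hypothesis and the poles in Theorem~\ref{thm:ext}}

\begin{ex}
Assume that $D$ is reduced and that $(X,D)$ is not log canonical. A local generator of $\sO_X(m(K_X+D))$ is a field of degree $m\dim X$ on the trivial line bundle. It is logarithmic along $D$, but not along any divisor of discrepancy less than $-1$. For reduced pairs, the conclusion of Theorem~\ref{thm:ext} on all open subsets is thus equivalent to log canonicity.
\end{ex}

\begin{ex}\label{ex:quot}
The smooth locus of $\bC^2/\pm1$ carries a flat line bundle with monodromy $-1$ around the exceptional curve of the minimal resolution. Logarithmic poles are therefore needed even over klt points.
\end{ex}

\part{APPLICATIONS OF THE BOUND}\label{part:app}

\section{Extension to resolutions}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Apply Theorem~\ref{thm:main} with $P=0$ and $B=0$. By Lemma~\ref{lem:elementary}, every component of $\wt D$ has a lattice that is stable under all letters. These finitely many lattices and $\sE|_{\wt X\setminus\wt D}$ define a reflexive sheaf $\wt\sE$ on $\wt X$. An operator of degree $k$ maps $\wt\sE$ to $\wt\sE\otimes\Omega^1_{\wt X}(\log\wt D)^{\otimes k}$ in codimension one. The target is reflexive, so it does so everywhere.

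There is a further log resolution on which the pull-back of $\wt\sE$ is locally free modulo torsion. Logarithmic forms pull back to logarithmic forms. The operators therefore pull back with logarithmic poles, and they pass to the torsion-free quotient.
\end{proof}

\section{Pull-back of differential systems}

\begin{thm}[Semicontinuity of the Poincar\'e rank on lc pairs]\label{thm:pullback}
In the setting of Theorem~\ref{thm:main}, assume that $(X,D)$ is log canonical. Let $\gamma:Z\to X$ be a morphism from a normal variety whose image meets $X^\circ\setminus\supp P$. Then the pulled-back system satisfies $\rho_{E}\leq\ord_{E}\gamma^*P$ for every prime divisor $E\subset Z$. In particular, systems that are logarithmic along $\lfloor D\rfloor$ pull back to logarithmic systems.
\end{thm}

\begin{proof}
Choose a resolution $\pi:Y\to X$ that is an isomorphism over $X^\circ$, such that $Y\setminus X^\circ=\bigcup E_j$ is an snc divisor and $\sE$ extends to a vector bundle on $Y$. Theorem~\ref{thm:main} gives $\sum\rho_{E_j}E_j\leq\pi^*P$. By the valuative criterion, $\gamma$ lifts to a morphism $g$ to $Y$ near the generic point of $E$.

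Near the image of that point, choose a frame of the extended bundle and a basis of the vector fields that are logarithmic along $\sum E_j$. The matrices $G_w$ have poles only along the $E_j$. Given $\varepsilon>0$, Lemma~\ref{lem:elementary} bounds their pole order along $E_j$ by $(\rho_{E_j}+\varepsilon)|w|+C$.

Logarithmic forms pull back to logarithmic forms. By the chain rule, the matrix of a word of weight $N$ of the pulled-back system is therefore an $\sO_{Z,E}$-linear combination of matrices $g^*G_w$ with $|w|\leq N$. Lemma~\ref{lem:elementary} gives $\rho_E\leq\sum_j(\rho_{E_j}+\varepsilon)\ord_Eg^*E_j$. Now let $\varepsilon$ tend to zero.
\end{proof}

\part{LEADING TERMS ON DLT PAIRS}\label{part:lead}

\section{The leading term along a divisor}\label{sec:lead}

For an ordinary differential equation, a ramified change of frame makes the leading coefficient at an irregular point non-nilpotent, \cite[Sect.~11]{Katz}. We need a version for operators that do not commute. The construction of the norm below is modelled on the theory of the joint spectral radius, \cite{RS}. We keep the notation of Section~\ref{ssec:rank}, and fix $x\in K$ with $v(x)=1$.

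\subsection{Adapted bases}

Given $\sigma>0$, call a basis of $M$ \emph{$\sigma$-adapted} if it is orthogonal for a norm $\nu$ with $\nu(T_a)\geq-\sigma|a|$ for all letters. Equivalently, $\nu(A_a)\geq-\sigma|a|$. This property does not depend on $\theta_1,\dots,\theta_n$, and it persists in finite unramified extensions of $(K,v)$.

\begin{obs}\label{obs:adapted}
Consider a $\sigma$-adapted basis and a non-empty word $w$. Expanding $T_w=\prod(\theta_a+A_a)$ gives $\nu(T_w-A_w)\geq-\sigma(|w|-1)$. The same bound holds for $G_w-A_w$, which has the same values on the basis. Hence
\begin{equation}\label{eq:congr}
v(\tr A_w)\geq-\sigma|w|\qquad\text{and}\qquad v(\tr G_w-\tr A_w)>-\sigma|w|.
\end{equation}
Suppose that $\sigma|w|$ is an integer, and let $c(w)\in\bC(E)$ be the residue class of $x^{\sigma|w|}\tr A_w$. The map $x^{\sigma|w|}A_w$ preserves the lattice $\{\nu\geq0\}$. If $\lambda_1,\dots,\lambda_r$ are the eigenvalues of its reduction modulo $x$, then
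\begin{equation}\label{eq:power}
c(w^j)=\lambda_1^j+\cdots+\lambda_r^j\qquad\text{for all }j\geq1.
\end{equation}
Let $\lambda_i\neq0$. Inverting a Vandermonde matrix in characteristic zero expresses $\lambda_i^j$ as a linear combination of $c(w^j),\dots,c(w^{j+r-1})$, with coefficients independent of $j$.
\end{obs}

\subsection{Main result of this section}

\begin{prop}[Existence of a non-nilpotent leading term]\label{prop:lead}
Assume that $\rho:=\rho_E>0$. Then there are a $\rho$-adapted basis and a non-empty word $w$ such that $v(\tr A_w)=-\rho|w|$. In particular, $\rho_E$ is rational.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:lead}}

\subsubsection{An almost optimal norm}

Let $N$ be an upper bound for the weights of all words of length less than $2^r$. Choose $\sigma>\rho$ so close to $\rho$ that
$$
\sigma':=\frac{N+1}{N+2}\,\sigma<\rho.
$$
Take a $\sigma$-adapted basis with norm $\nu_0$, and write $T_a=\theta_a+A_a$ in this basis. Let $s$ be the largest among $\sigma'$ and the numbers $-v(\tr A_w)/|w|$, where $w$ runs over the non-empty words of length less than $2^r$. Then $\sigma'\leq s\leq\sigma$, and
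$$
c:=N(\sigma-s)\leq\frac{N}{N+2}\,\sigma<s.
$$
By Fact~\ref{fact:procesi}, every $A_w$ is a sum of terms $\varphi A_u$ with $|u|\leq N$ and $v(\varphi)\geq-s(|w|-|u|)$. Since $\nu_0(A_u)\geq-\sigma|u|$, we obtain
$$
\nu_0(A_w)\geq-s|w|-c\qquad\text{for all words }w.
$$

\subsubsection{Improving the norm}

Including the empty word, set
$$
\nu(m):=\inf_w\bigl(\nu_0(A_wm)+s|w|\bigr).
$$
This is a norm with $\nu_0-c\leq\nu\leq\nu_0$ and $\nu(A_a)\geq-s|a|$. From $\nu_0(\theta_a)\geq0$ we get $\nu(\theta_a)\geq-c>-s$. Consequently $\nu(T_a)\geq-s|a|$, and so $s\geq\rho>\sigma'$. By the definition of $s$, there is then a word $w$ with $v(\tr A_w)=-s|w|$.

Now pass to a basis that is orthogonal for $\nu$, and write $T_a=\theta'_a+A'_a$ in it. This basis is $s$-adapted. The linear map $A'_a-A_a=\theta_a-\theta'_a$ satisfies $\nu(A'_a-A_a)\geq-c>-s|a|$. It follows that $\nu(A'_w-A_w)>-s|w|$, and hence $v(\tr A'_w)=-s|w|$.

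\subsubsection{End of proof}

It remains to show that $s\leq\rho$. Apply Observation~\ref{obs:adapted} to the new basis. Since $c(w)\neq0$, some $\lambda_i$ is non-zero, so $c(w^j)\neq0$ for infinitely many $j$. For these $j$, \eqref{eq:congr} gives $v(\tr G_{w^j})=-sj|w|$. Lemma~\ref{lem:elementary} now implies $s\leq\rho$. \qed

\section{Poles of the leading term}\label{sec:poles}

An adapted basis is only defined at the generic point of $E$. It may have poles along many other divisors, over which we have no control. We show that these do not affect the classes $c(w)$.

\subsection{Main result of this section}

Let $V$ be a smooth variety and $\zeta\in V$ a point of codimension two, with local ring $\sO_\zeta$. Let $x,y,t_3,\dots,t_n$ be \'etale coordinates near $\zeta$ such that $x,y$ generate the maximal ideal. Consider a system on a dense open subset of $V$, in one of two situations.
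\begin{enumerate}
\item[(a)] The open subset meets all prime divisors through $\zeta$ other than $\{x=0\}$ and $\{y=0\}$. Set $\theta_2:=y\partial_y$, and let $\rho'$ be an upper bound for the Poincar\'e rank along $\{y=0\}$.
\item[(b)] The open subset meets all prime divisors through $\zeta$ other than $\{x=0\}$. Set $\theta_2:=\partial_y$ and $\rho':=0$.
\end{enumerate}
In both cases set $\theta_1:=x\partial_x$ and $\theta_i:=\partial_{t_i}$ for $i\geq3$. This is a basis of the logarithmic derivations along $E:=\{x=0\}$, and in case (a) also along $\{y=0\}$.

\begin{prop}[Poles of the leading term in codimension two]\label{prop:poles}
Let $\rho>0$, and let $e$ be a $\rho$-adapted basis along $E$. For every non-empty word $w$ with $\rho|w|\in\mathbb Z$, the rational function $c(w)$ on $E$ has order at least $-\rho'|w|$ at $\zeta$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:poles}}

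\subsubsection{A basis without extra poles}

Extend the bundle to a reflexive sheaf on $V$. Its stalk at $\zeta$ is free, because $\sO_\zeta$ is regular of dimension two. Let $f$ be a basis of the stalk, and let $G^f_u$ be the matrices of Notation~\ref{not:words} for this basis. Their entries lie in $\sO_\zeta[1/xy]$, and in case (b) even in $\sO_\zeta[1/x]$.

Fix $\varepsilon>0$. There is a constant $C$ such that, for all words $u$, the entries of $G^f_u$ have
\begin{itemize}
\item order at least $-\rho|u|-C$ along $\{x=0\}$, and
\item order at least $-(\rho'+\varepsilon)|u|-C$ along $\{y=0\}$.
\end{itemize}
The first estimate holds because a $\rho$-adapted basis exists. The second is Lemma~\ref{lem:elementary} in case (a), and is trivial in case (b).

\subsubsection{An estimate with bounded error}

Write $e=f\cdot g$ with $g\in{\rm GL}_r(\bC(V))$. By \eqref{eq:leibniz}, the matrices for the basis $e$ are
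$$
G_w=\sum_{u\subseteq w}g^{-1}\,G^f_u\,\theta_{w\setminus u}(g).
$$
Logarithmic derivations do not lower the order along $E$. The term indexed by $u$ thus has order at least $-\rho|u|-C_1$ along $E$, with $C_1$ independent of $w$ and $u$. This exceeds $-\rho|w|$ as soon as $|w|-|u|>C_1/\rho$.

Let $b_w$ be the trace of the sum of the remaining terms. By \eqref{eq:congr}, the function $x^{\rho|w|}b_w$ is regular at the generic point of $E$ and restricts to $c(w)$.

The remaining terms involve only finitely many derivatives of $g$, independently of $w$. There is therefore one element $h\in\sO_\zeta\setminus x\sO_\zeta$ such that
$$
h\,y^{N_w}\,b_w\in\sO_\zeta[1/x]\quad\text{for all }w,\qquad\text{where }N_w:=\lceil(\rho'+\varepsilon)|w|+C\rceil.
$$
The function $h\,y^{N_w}x^{\rho|w|}b_w$ has no pole along $E$, so it lies in $\sO_\zeta$. Restricting to $E$ gives
$$
\ord_\zeta c(w)\geq-(\rho'+\varepsilon)|w|-C_2,
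$$
with $C_2$ independent of $w$.

\subsubsection{Removing the error}

Fix $w$ and apply this estimate to all powers $w^j$. Extend $\ord_\zeta$ to an algebraic closure of $\bC(E)$. By the last sentence of Observation~\ref{obs:adapted}, every non-zero $\lambda_i$ satisfies
$$
j\ord_\zeta\lambda_i\geq-(\rho'+\varepsilon)\,j|w|-C_3\qquad\text{for all }j\geq1.
$$
Let $j$ tend to infinity, and then let $\varepsilon$ tend to zero. We obtain $\ord_\zeta\lambda_i\geq-\rho'|w|$, and \eqref{eq:power} for $j=1$ finishes the proof. \qed

\section{A numerical inequality on boundary components}

\subsection{Main result of this section}

Let $(Y,\Delta)$ be a $\bQ$-factorial dlt pair. Consider a differential system on an open subset of $Y$ that meets every prime divisor not contained in $\lfloor\Delta\rfloor$. Its \emph{Poincar\'e divisor} is
$$
\Pi:=\sum_{E\subset Y}\rho_E\cdot E.
$$
It is supported on $\lfloor\Delta\rfloor$, and it has rational coefficients by Proposition~\ref{prop:lead}.

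\begin{thm}[Positivity of the Poincar\'e divisor]\label{thm:ineq}
Let $S$ be a component of $\lfloor\Delta\rfloor$ with $\rho_S>0$. Let $S\to T$ be a projective surjective morphism, and let $F$ be a component of a general fibre, of dimension $d\geq1$. Let $\Gamma\geq\Delta_S|_F$ be a boundary such that $(F,\Gamma)$ is log canonical and $K_F+\Gamma$ is pseudo-effective. Then, for every ample divisor $H$ on $F$,
$$
\bigl(\Pi|_F+K_F+\Gamma\bigr)\cdot H^{d-1}\geq0.
$$
\end{thm}

\subsection{Proof of Theorem~\ref{thm:ineq}}

\subsubsection{The leading tensor}

Set $\rho:=\rho_S$, and choose a rational function $x_0$ on $Y$ of order one along $S$. Take a basis and a word $w=a_1\cdots a_l$ as in Proposition~\ref{prop:lead}, and put $m:=|w|$. Then $m\rho$ is an integer.

Let $\mathbf A_j$ be the matrix, in this basis, of the operator to which the letter $a_j$ belongs. Its entries are rational tensors of degree $|a_j|$. Multiply the matrices, using the tensor product on entries, and set
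$$
\Theta:=\tr(\mathbf A_1\cdots\mathbf A_l).
$$
This is a rational tensor of degree $m$ on $Y$. In any basis of logarithmic derivations along $S$, its components are traces $\tr A_{w'}$ of words of weight $m$. Therefore $x_0^{m\rho}\Theta$ is logarithmic at the generic point of $S$ and has a non-zero restriction
$$
\tau\in\bigl(\Omega^1_Y(\log S)\otimes\bC(S)\bigr)^{\otimes m}.
$$

Use the residue sequence at the generic point of $S$,
$$
0\to\Omega^1_{\bC(S)}\to\Omega^1_Y(\log S)\otimes\bC(S)\to\bC(S)\to0.
$$
Choose a maximal set of tensor slots, possibly empty, such that applying the residue to $\tau$ in these slots gives a non-zero result $\tau_1$. By maximality, $\tau_1$ is killed by the residue in each remaining slot. So $\tau_1$ is a non-zero rational tensor on $S$, of degree at most $m$.

\subsubsection{The divisor of $\tau_1$}

The $\bQ$-Cartier divisor $Q:=m\Pi-m\rho\Div(x_0)$ does not contain $S$. We claim that
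\begin{equation}\label{eq:effective}
\Div_{\Delta_S}\tau_1+Q|_S\geq0.
\end{equation}

Let $Z\subset S$ be a prime divisor, and let $\gamma:V\to Y$ be a local cover as in Fact~\ref{fact:cover}. Choose a point $\zeta$ over the generic point of $Z$, and a component $S_V$ of $\gamma^{-1}(S)$ through $\zeta$. Choose coordinates as in Section~\ref{sec:poles}, such that $S_V=\{x=0\}$ and $\gamma^*\lfloor\Delta\rfloor$ is either $\{xy=0\}$ or $\{x=0\}$. These are the cases (a) and (b).

Near $\zeta$, write $\gamma^*\Pi=\rho\Div(x)+\rho'\Div(y)$, so that $\rho'=0$ in case (b). As $\gamma$ is \'etale in codimension one, our basis stays $\rho$-adapted along $S_V$, and $\rho'$ bounds the Poincar\'e rank along $\{y=0\}$. For the same reason $\gamma^*x_0=\varphi x$, where $\varphi$ is a unit at the generic point of $S_V$.

By Proposition~\ref{prop:poles}, all components of $\gamma^*\tau$ with respect to $\theta_1,\dots,\theta_n$ have order at least
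$$
m\rho\ord_\zeta(\varphi|_{S_V})-m\rho'=-\ord_\zeta(\gamma^*Q|_{S_V})
$$
at $\zeta$. The residue is contraction with $\theta_1$. The same bound therefore holds for the coefficients of $\gamma^*\tau_1$ in the frame $dy/y,dt_3,\dots,dt_n$ in case (a), and in the frame $dy,dt_3,\dots,dt_n$ in case (b).

Let $\delta$ be the coefficient of $Z$ in $\Delta_S$, let $e$ be the ramification index of $S_V\to S$ at $\zeta$, and let $\delta'$ be the coefficient of $(\gamma^*\Delta-S_V)|_{S_V}$ at $\zeta$. Adjunction gives $1-\delta'=e(1-\delta)\geq0$. Hence $\delta'=1$ in case (a), and $0\leq\delta'\leq1$ in case (b). In both cases, the order of $\gamma^*\tau_1$ computed with the coefficient $\delta'$ satisfies the bound above. Observation~\ref{obs:cover} now gives \eqref{eq:effective} along $Z$.

\subsubsection{Restriction to a general fibre}

Next use the sequence
$$
0\to\Omega^1_{\bC(T)}\otimes\bC(S)\to\Omega^1_{\bC(S)}\to\Omega^1_{\bC(S)/\bC(T)}\to0.
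$$
Project $\tau_1$ to the relative differentials in a maximal set of slots for which the result is non-zero. The other slots then lie in $\Omega^1_{\bC(T)}\otimes\bC(S)$. Expand them in a basis of $\Omega^1_{\bC(T)}$, and let $\tau_2$ be a non-zero coefficient. It is a relative tensor of some degree $k\leq m$.

A prime divisor $Z\subset S$ that dominates $T$ is generically smooth over $T$. The coordinates of Section~\ref{ssec:orders} along $Z$ can thus be chosen to include coordinates of $T$. In such coordinates, the coefficients of $\tau_2$ are $\bC(T)$-linear combinations of coefficients of $\tau_1$ with the same number of factors $dz_1$. So the bound \eqref{eq:effective} along $Z$ passes to $\tau_2$.

Only finitely many divisors occur in $Q|_S$, in $\Delta_S$ or as poles of $\tau_2$. A general fibre misses those that do not dominate $T$, and meets the others transversely at general points. It meets any given subset of codimension two in codimension at least two. Since $\Gamma\geq\Delta_S|_F$, the restriction $\tau_F:=\tau_2|_F$ is therefore a non-zero rational tensor with
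$$
\Div_\Gamma\tau_F+Q|_F\geq0.
$$

\subsubsection{End of proof}

We have $Q\sim_\bQ m\Pi$. Lemma~\ref{lem:CP} and the pseudo-effectivity of $K_F+\Gamma$ give
$$
-m\,\Pi|_F\cdot H^{d-1}\leq\Div_\Gamma\tau_F\cdot H^{d-1}\leq k\,(K_F+\Gamma)\cdot H^{d-1}\leq m\,(K_F+\Gamma)\cdot H^{d-1}.
$$
Dividing by $m$ proves Theorem~\ref{thm:ineq}. \qed

\part{PROOF OF THEOREM~\ref{thm:main}}\label{part:proof}

\section{Idea of the proof}

Suppose that $X$ has an isolated log canonical singularity that is resolved by a single smooth divisor $E$, with $-E|_E$ ample. Then $-K_E$ is ample or numerically trivial, so $E$ carries a log canonical boundary $\Gamma$ with $K_E+\Gamma\equiv0$. If a connection had $\rho_E>0$, then Theorem~\ref{thm:ineq} would show that $E|_E$ has non-negative degree. This is absurd.

In general there are many exceptional divisors, and their canonical classes have no definite sign. The minimal model program provides models on which the sign is known. We prove the bound on the last model first, and then go backwards through the program.

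\section{Proof of Theorem~\ref{thm:main}}

\subsection{Setup}

There is nothing to prove for curves, so assume that $\dim X\geq2$. Let $E$ be a prime divisor over $X$. Choose a log resolution $Y_0$ of $(X',D')$ on which $E$ is a divisor, and run the program of Fact~\ref{fact:MMP}.

The divisor $\lfloor\Delta_i\rfloor$ contains the strict transform of $\lfloor D\rfloor$ and all prime divisors on $Y_i$ that are exceptional over $X$. Every other prime divisor meets $X^\circ$. Theorem~\ref{thm:ineq} thus applies on each $(Y_i,\Delta_i)$.

Let $\Pi_i$ be the Poincar\'e divisor on $Y_i$, let $P_i$ and $B_i$ be the pull-backs of $P$ and $B$, and set
$$
R_i:=\Pi_i-P_i-B_i.
$$
The coefficient of a prime divisor in $R_i$ depends only on its valuation. A divisor $S$ with positive coefficient has $\rho_S>0$, since $P_i$ and $B_i$ are effective. We prove by descending induction on $i$ that $R_i\leq0$. The case $i=0$ gives the theorem.

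\subsection{The last model}

Suppose that $R_\ell^+\neq0$. By the hypothesis on $P$, this divisor is exceptional over $X$. Lemma~\ref{lem:neg}, applied to $Y_\ell\to X$, gives a component $S$ of $R_\ell^+$ and a component $F$ of a general fibre, of dimension $d$, with
$$
R_\ell|_F\cdot H^{d-1}<0.
$$
Set $\Gamma:=\Delta_S|_F$. The pair $(F,\Gamma)$ is log canonical. Since $F$ maps to a point of $X$, we have $P_\ell|_F\equiv0$ and
$$
K_F+\Gamma\equiv(K_{Y_\ell}+\Delta_\ell)|_F\equiv-B_\ell|_F.
$$
This class is nef, because $-B$ is $\mu$-ample. Theorem~\ref{thm:ineq} then gives $R_\ell|_F\cdot H^{d-1}\geq0$, a contradiction. Hence $R_\ell\leq0$.

\subsection{The inductive step}

Assume that $R_{i+1}\leq0$. If $Y_i\dashrightarrow Y_{i+1}$ is a flip, the two models have the same prime divisors, and $R_i\leq0$.

Otherwise the step is a morphism that contracts one prime divisor $S$, and $R_i^+$ is a multiple of $S$. Suppose that it is non-zero. Lemma~\ref{lem:neg}, applied to $Y_i\to Y_{i+1}$, gives a component $F\subseteq S$ of a general fibre, of dimension $d$, with $R_i|_F\cdot H^{d-1}<0$. As $F$ maps to a point of $X'$, both $P_i$ and $B_i$ are numerically trivial on $F$. Therefore
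$$
\Pi_i|_F\cdot H^{d-1}<0.
$$
The divisor $-(K_F+\Delta_S|_F)$ is ample. Let $A$ be a general member of its $N$-th multiple, for $N$ large and divisible, and set $\Gamma:=\Delta_S|_F+\frac1NA$. Then $(F,\Gamma)$ is log canonical and $K_F+\Gamma\equiv0$. Theorem~\ref{thm:ineq} gives $\Pi_i|_F\cdot H^{d-1}\geq0$, again a contradiction. So $R_i\leq0$, and Theorem~\ref{thm:main} is proved. \qed

\end{document}
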